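\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\D{\mathbb D}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\F{\mathcal F}
\def\T{\mathcal T}
\def\orb{\mathcal O}
\def\la{\lambda}
\def\e{\varepsilon}
\def\dist{\operatorname{dist}}
\def\Id{\operatorname{Id}}

\begin{document}

\title[Liv\v{s}ic Theorem for pairs of matrix cocycles]
{Liv\v{s}ic Theorem for pairs of matrix cocycles without fiber bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two $C^\infty$ matrix cocycles with equal periodic data over a transitive Anosov diffeomorphism are $C^\infty$ cohomologous. No bunching is assumed. In finite regularity we find the exact threshold. Let $\la$ be the rate of hyperbolicity of the base, and let $\kappa$ be the supremum of the differences between Lyapunov exponents at a periodic orbit. For $C^r$ cocycles, $r>0$, equal periodic data imply continuous cohomology if $\kappa<2r\la$, and there are counterexamples for every $\kappa\ge 2r\la$. The conjugacy is $C^\beta$ for all $\beta<\min\{r,2r-\kappa/\la\}$, and this bound is optimal. For H\"older cocycles the base may be any transitive homeomorphism with the closing property, and the range of $\kappa$ is twice the one allowed by fiber bunching.
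\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $f:X\to X$ be a hyperbolic dynamical system. Two functions $A,B:X\to GL(m,\R)$, and the cocycles $\A,\B$ that they generate, are {\em cohomologous} if there is a {\em conjugacy} $C:X\to GL(m,\R)$ such that
\begin{equation}\label{C}
A(x)=C(fx)\,B(x)\,C(x)^{-1}\qquad\text{for all } x\in X.
\end{equation}
We ask whether a continuous conjugacy must exist when the cocycles have {\em equal periodic data}, that is,
\begin{equation}\label{P}
A(f^{n-1}p)\cdots A(p)=B(f^{n-1}p)\cdots B(p)\qquad\text{whenever } f^np=p .
\end{equation}

For Abelian groups the answer is given by the theorem of Liv\v{s}ic \cite{Liv1,Liv2}. For $B=\Id$ and an arbitrary H\"older $A$ a positive answer is the main theorem of Kalinin \cite{K}. It was later extended to Banach rings \cite{GG} and to groups of diffeomorphisms \cite{AKL}. In a non-Abelian group the problem for two cocycles cannot be reduced to the case $B=\Id$. It was solved by Parry \cite{P} for compact groups, by Schmidt \cite{Sch} for cocycles of bounded distortion, and by Backes \cite{B} and Sadovskaya \cite{S15} for {\em fiber bunched} matrix cocycles. Recently Kalinin and Sadovskaya \cite{KS} treated cocycles whose periodic Lyapunov exponents are nearly constant, which split into fiber bunched blocks by a theorem of DeWitt and Gogolev \cite{DG}. See \cite{KS,S26} for current accounts of the area. In these results the growth assumptions provide stable and unstable holonomies, from which the conjugacy is built.

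In this paper we work without holonomies for $\A$ and $\B$. We show that for $C^\infty$ cocycles no growth assumption is needed. In every finite regularity some assumption is needed, and we find the sharp one in terms of the following two numbers, $\la$ and $\kappa$.

\vskip.2cm
\noindent{\bf Definition.} A homeomorphism $f$ of a compact metric space $X$ has the {\em closing property with exponent} $\la>0$ if there are $c,\delta_0>0$ with the following property. Whenever $n>0$ and $\dist(x,f^nx)<\delta_0$, there is a point $p=f^np$ with
\begin{equation}\label{closing}
\dist(f^ix,f^ip)\le c\,\dist(x,f^nx)\,e^{-\la\min\{i,n-i\}},\qquad i=0,\dots,n.
\end{equation}
We call $f$ {\em transitive} if for any nonempty open sets $U,V$ there are arbitrarily large $n$ with $f^nU\cap V\ne\emptyset$.
\vskip.2cm

If $X$ has no isolated points, transitivity is equivalent to the existence of a dense orbit. Condition \eqref{closing} is the first part of the closing property in \cite{K}. It holds for subshifts of finite type and locally maximal hyperbolic sets \cite{KH}. For an Anosov diffeomorphism it holds with any $\la>0$ such that, for some constant $K$,
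\begin{equation}\label{rate}
\|Df^n|_{E^s}\|\le Ke^{-\la n}\quad\text{and}\quad\|Df^{-n}|_{E^u}\|\le Ke^{-\la n}\qquad\text{for all } n\in\N .
\end{equation}

\vskip.2cm
\noindent{\bf Definition.} The {\em spread} $\kappa(\B)$ of a continuous cocycle $\B$ is the supremum of $\frac1n\log|\rho/\rho'|$ over all periodic points $p=f^np$ and all pairs of eigenvalues $\rho,\rho'$ of $B(f^{n-1}p)\cdots B(p)$.
\vskip.2cm

The spread is always finite. With respect to the rate $\la$, fiber bunching of an $\alpha$-H\"older cocycle amounts to $\kappa(\B)<\alpha\la$, see \cite{S15}. Our first theorem doubles this range.

\begin{theorem}\label{holder}
Let $f$ be a transitive homeomorphism of a compact metric space $X$ with the closing property with exponent $\la$. Let $A,B:X\to GL(m,\R)$ be $\alpha$-H\"older functions, $0<\alpha\le1$, with equal periodic data, and suppose that
$$\kappa=\kappa(\B)<2\alpha\la .$$
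Then there is a H\"older continuous $C:X\to GL(m,\R)$ satisfying \eqref{C}. It is $\alpha$-H\"older if $\kappa<\alpha\la$, and $\beta$-H\"older for every $\beta<2\alpha-\kappa/\la$ otherwise.
\end{theorem}

For $B=\Id$ we have $\kappa=0$, which gives the Liv\v{s}ic Theorem of \cite{K}.

Fiber bunching gains nothing from regularity beyond Lipschitz. Our condition keeps improving with the regularity, and it disappears in the limit. For $r=k+\tau$, where $k\ge0$ is an integer and $0<\tau\le1$, we call a function $C^r$ if its $k$-th derivative exists and is $\tau$-H\"older. For integer $r$ this is slightly weaker than the usual meaning. The following is our main result.

\begin{theorem}\label{smooth}
Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism of a compact manifold $X$, and let $A,B:X\to GL(m,\R)$ have equal periodic data.
\begin{itemize}
\item[(i)] If $A$ and $B$ are $C^\infty$, then there is a $C^\infty$ function $C:X\to GL(m,\R)$ satisfying \eqref{C}.
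\item[(ii)] If $A$ and $B$ are $C^r$, $1<r<\infty$, and $\kappa=\kappa(\B)<2r\la$ with $\la$ as in \eqref{rate}, then there is a solution $C$ of \eqref{C} which is $C^\beta$ for every $\beta<\min\{r,\,2r-\kappa/\la\}$.
\end{itemize}
\end{theorem}

Regularity results such as \cite{NT,GL} improve the smoothness of a solution which is already known to exist. The main point here is existence.

\vskip.2cm
\noindent{\bf Remark.} We prove both theorems under an assumption weaker than \eqref{P}. It suffices that the two products in \eqref{P} be conjugate at every periodic point, and that at the periodic points of some nonempty open set $V$ they be conjugate by a function $C_0:V\to GL(m,\R)$ of the same regularity as $A$ and $B$. If $A$, $B$ and $C_0$ take values in a closed subgroup $G$, then so does $C$. Conjugacy of the periodic data alone is not sufficient \cite{S13}.

\vskip.2cm
\noindent{\bf Remark.} As in \cite{K}, we measure hyperbolicity by a single rate $\la$. The bunching condition in \cite{S15} allows rates depending on the point, and some results in \cite{S15,KS} require H\"older continuity of $C_0$ at one point only. We do not pursue these refinements.
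\vskip.2cm

Next we show that the answer to the question above is negative for general H\"older cocycles, and even for $C^r$ cocycles with any finite $r$. The examples appear exactly where the two theorems stop.

\begin{theorem}\label{example}
Let $f$ be the automorphism $\left(\begin{smallmatrix}5&3\\3&2\end{smallmatrix}\right)$ of $\mathbb T^2$, and let $e^{\pm\la}$, $\la>0$, be its eigenvalues. For any real $r>0$ and $\kappa>0$ there are $C^r$ functions $A,B:\mathbb T^2\to GL(2,\R)$ with equal periodic data and $\kappa(\B)=\kappa$ such that
\begin{itemize}
\item[(i)] if $\kappa\ge2r\la$, then \eqref{C} has no continuous solution;
\item[(ii)] if $\kappa<2r\la$, then \eqref{C} has no $C^\beta$ solution with $\beta>2r-\kappa/\la$.
\end{itemize}
\end{theorem}

Clearly, $C$ cannot in general be more regular than the cocycles. So the regularity in Theorems \ref{holder} and \ref{smooth} is optimal, except possibly for the endpoint.

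We deduce Theorems \ref{holder} and \ref{smooth} from a Liv\v{s}ic theorem for sections. In it the return maps are required to fix one vector only. It covers two settings:
\begin{itemize}
\item[(H)] $0<r\le1$, and $f$, $\la$ are as in Theorem \ref{holder};
\item[(S)] $1<r\le\infty$, and $f$, $\la$ are as in Theorem \ref{smooth}.
\end{itemize}

\begin{theorem}\label{section}
In the setting {\rm(H)} or {\rm(S)}, let $F:X\to GL(d,\R)$ and $v:X\to\R^d$ be $C^r$ functions, and let $0\le\kappa<2r\la$. Suppose that whenever $f^np=p$, the matrix $\F(p,n)=F(f^{n-1}p)\cdots F(p)$ satisfies
\begin{equation}\label{fix}
\F(p,n)\,v(p)=v(p),
\end{equation}
and the moduli of its eigenvalues lie in $[e^{-\kappa n},e^{\kappa n}]$.

Then there is an open dense set $U\subset X$ such that for every periodic point $q\in U$ there is a continuous function $w:X\to\R^d$ with the following properties.
\begin{itemize}
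\item[(a)] $w(q)=v(q)$, and $w(fx)=F(x)w(x)$ for all $x\in X$.
\item[(b)] $w$ is $C^\beta$ for every $\beta<\min\{r,2r-\kappa/\la\}$. If $r\le1$ and $\kappa<r\la$, then $w$ is $C^r$.
\item[(c)] For every neighborhood $V$ of $q$, all values of $w$ lie in the closure of the set $\{\F(p,l)v(p):\ p\in V\text{ is periodic},\ l\in\N\}$.
\end{itemize}
\end{theorem}

The proof starts from the observation that the iterates of $v$ span an invariant bundle over an open dense set, and that the periodic data on this bundle are trivial. This allows us to define $w$ on the stable and unstable sets of $q$, and to check that the two definitions agree at homoclinic points. Matching at homoclinic points is a known scheme, see \cite{P,Sch,B,S15}, where the resulting function is controlled by holonomies. We instead let the $C^r$ norm of $w$ grow along the stable and unstable sets, and compare this growth with the speed at which they fill $X$. Of the allowed spread $2r\la$, one half is compensated by contraction along these sets and the other half by their density. In the smooth case we finish with a version of Journ\'e's lemma \cite{J} for bounds that deteriorate as the leaves become denser.

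%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cocycles and homoclinic points}\label{prelim}

In this section $f$ is transitive and has the closing property with constants $c,\delta_0,\la$. Then the same is true for $f^{-1}$, and periodic points are dense. We rescale the metric so that $\operatorname{diam}X\le1$. The letter $K$ denotes constants which may change from line to line.

\subsection{Cocycles}
The cocycle generated by $F:X\to GL(d,\R)$ is given by $\F(x,0)=\Id$,
$$\F(x,n)=F(f^{n-1}x)\cdots F(x),\quad\text{and}\quad\F(x,-n)=\F(f^{-n}x,n)^{-1},\qquad n\in\N .$$
It satisfies $\F(x,n+k)=\F(f^kx,n)\F(x,k)$. We use the following case of \cite[Theorem 1.3]{K}. As remarked after Theorem 1.4 in that paper, it needs the closing property only in the form \eqref{closing}.

\begin{theorem}[Kalinin]\label{kalinin}
Let $F$ be H\"older continuous. Suppose that the moduli of the eigenvalues of $\F(p,n)$ lie in $[e^{-\kappa n},e^{\kappa n}]$ whenever $f^np=p$. Then for every $\kappa'>\kappa$ there is $K$ such that
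\begin{equation}\label{growth}
\|\F(x,n)^{\pm1}\|\le Ke^{\kappa'|n|}\qquad\text{for all } x\in X,\ n\in\Z .
\end{equation}
\end{theorem}

\subsection{Stable and unstable sets}
We set
$$d^s(x,y)=\sup_{i\ge0}e^{\la i}\dist(f^ix,f^iy),\qquad d^u(x,y)=\sup_{i\ge0}e^{\la i}\dist(f^{-i}x,f^{-i}y).$$
These quantities may be infinite. They satisfy the triangle inequality and are at least $\dist(x,y)$. Also $d^s(fx,fy)\le e^{-\la}d^s(x,y)$.

\begin{lemma}\label{bracket}
If $\dist(x,z)<\delta_0$, then there is a point $y$ such that $d^u(x,y)\le c\dist(x,z)$ and $d^s(y,z)\le c\dist(x,z)$.
\end{lemma}

\begin{proof}
By transitivity there are $z_j\to z$ and $n_j\to\infty$ with $x_j=f^{n_j}z_j\to x$. For large $j$, let $p_j=f^{n_j}p_j$ be given by the closing property. For $0\le i\le n_j/2$, both $\dist(f^ip_j,f^iz_j)$ and $\dist(f^{-i}p_j,f^{-i}x_j)$ are at most $c\dist(x_j,z_j)e^{-\la i}$. So we can take for $y$ any limit point of the sequence $p_j$.
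\end{proof}

We write $[x,z]$ for any such point $y$. Now we fix a periodic orbit $\orb$, and for $R>0$ we define
$$W^s_R=\{x:\ d^s(x,o)\le R\text{ for some }o\in\orb\},\qquad W^s=\bigcup_{R>0}W^s_R .$$
We define $W^u_R$ and $W^u$ in the same way using $d^u$, and put $H_R=W^s_R\cap W^u_R$ and $H=W^s\cap W^u$. For $n\ge0$ we have
\begin{equation}\label{shift}
f^nW^s_R\subset W^s_{Re^{-\la n}},\qquad\text{and}\qquad f^{-n}W^s_R\subset W^s_{Re^{\la n}}\ \text{ if } R\ge1 .
\end{equation}

\begin{lemma}\label{dense}
There is $c_1\ge1$ such that for all $R\ge1$ every point of $X$ is within distance $c_1/R$ of a point of $H_R$.
\end{lemma}

\begin{proof}
Suppose that $z\in W^s_L$, $L\ge1$, and $\dist(f^nx,z)<\delta_0$. Then the point $x^+=f^{-n}[f^nx,z]$ satisfies
\begin{equation}\label{xplus}
\dist(x,x^+)\le c\delta_0e^{-\la n}\qquad\text{and}\qquad x^+\in W^s_{(L+c\delta_0)e^{\la n}} .
\end{equation}
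Taking $z\in\orb$ and using transitivity, we see that $W^s$ is dense. By compactness, there is $L$ such that every point is at distance less than $\delta_0$ from $W^s_L$. With this $L$, a point $x^+$ satisfying \eqref{xplus} exists for every $x$ and every $n\ge0$.

Replacing $f$ by $f^{-1}$, we obtain a corresponding point $x^-\in W^u$. For all large $n$, uniformly in $x$, the point $[x^-,x^+]$ is defined, belongs to $H_{Ke^{\la n}}$, and is within $Ke^{-\la n}$ of $x$. This proves the lemma for large $R$. Since $H_R\supset\orb$, the remaining $R$ are covered by increasing $c_1$.
\end{proof}

\subsection{Norms along the leaves}\label{leaves}
Let $r=k+\tau>1$, with $k\in\N$ and $0<\tau\le1$. For a function $g$ on a closed Euclidean ball, we denote by $\|g\|_0$ the supremum norm and by $[g]_r$ the $\tau$-H\"older constant of $D^kg$. We set $\|g\|_r=\max_{i\le k}\|D^ig\|_0+[g]_r$. For matrix functions this norm is equivalent to a Banach algebra norm. On the unit ball we have the standard interpolation inequalities
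\begin{equation}\label{interp}
\|D^ig\|_0\le K\|g\|_0^{1-i/r}\|g\|_r^{i/r}\le\eta\|g\|_r+K_\eta\|g\|_0,\qquad 0\le i\le k,\quad\eta>0 .
\end{equation}

In the setting (S) we use the following consequences of the Stable Manifold Theorem \cite{KH}. Let $\D$ be the closed unit ball of dimension $\dim E^s$. For any small radius there are embeddings $\varphi^s_x:\D\to X$, with $\varphi^s_x(0)=x$, onto the balls of that radius in the stable leaves. These maps and their inverses have derivatives of every order bounded uniformly in $x$. By \eqref{rate}, $d^s(x,\cdot)$ is uniformly small on $\varphi^s_x(\D)$ if the radius is small. Conversely, there is $\delta_1\in(0,1]$ such that
\begin{equation}\label{indisc}
d^s(x,y)\le\delta_1\quad\text{implies}\quad y=\varphi^s_x(t)\ \text{ with }\ |t|\le Kd^s(x,y).
\end{equation}
The same holds for the parametrizations $\varphi^u_x$ of the unstable discs. In the setting (H) we put $\delta_1=1$.

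%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{section}}\label{proof-section}

We assume that $r<\infty$. The set $U$ and the function $w$ constructed below do not depend on $r$, so the case $r=\infty$ follows by taking $r$ arbitrarily large.

We fix $\kappa'$ with $\kappa<\kappa'<2r\la$ and $\kappa'\ne r\la$. If $\kappa<r\la$, we take $\kappa'<r\la$. The number $\kappa'$ enters only the estimates, and can be taken arbitrarily close to $\kappa$. We set
$$\alpha=\min\{r,1\},\qquad a=\max\{0,\ \kappa'/\la-r\},\qquad b=a\alpha/r .$$
Then $a<r$, $\,b<\alpha$, and
\begin{equation}\label{sum}
r-a=\min\{r,\,2r-\kappa'/\la\},\qquad\sum_{i=0}^ne^{(\kappa'-r\la)i}\le Ke^{a\la n}.
\end{equation}
Theorem \ref{kalinin} gives \eqref{growth}, and clearly
\begin{equation}\label{Fhol}
\|F(x)^{\pm1}-F(y)^{\pm1}\|\le K\big(\dist(x,y)+\dist(fx,fy)\big)^\alpha .
\end{equation}
We use H\"older continuity in this form because it is inherited by the generator $\F(\cdot,-1)$ over $f^{-1}$, even if $f^{-1}$ is not Lipschitz. Thus each statement about stable sets below has an unstable counterpart with the same proof.

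\vskip.2cm
We begin with the bundle generated by $v$. We may assume that $v\not\equiv0$. Let
$$v_k(x)=\F(x,k)^{-1}v(f^kx)\qquad\text{and}\qquad E(x)=\operatorname{span}\{v_k(x):\ k\in\Z\}.$$
Since $F(x)v_{k+1}(x)=v_k(fx)$, we have $F(x)E(x)=E(fx)$. If $f^np=p$, then \eqref{fix} at the point $f^kp$ gives $v_{k+n}(p)=v_k(p)$. Also $\F(p,n)v_{k+n}(p)=v_k(p)$. Therefore
\begin{equation}\label{trivial}
\F(p,n)|_{E(p)}=\Id .
\end{equation}
Let $\ell=\max_x\dim E(x)$ and $U=\{x:\dim E(x)=\ell\}$. This set is nonempty, open and invariant, so it is dense by transitivity. We fix a periodic point $q\in U$ and use the notation of Section \ref{prelim} for its orbit $\orb$.

\begin{lemma}\label{proj}
The orthogonal projection $\Pi(x)$ onto $E(x)$ is a $C^r$ function of $x$ in a neighborhood of $\orb$.
\end{lemma}

\begin{proof}
Let $o\in\orb$, and let $v_{k_1}(o),\dots,v_{k_\ell}(o)$ be a basis of $E(o)$. Since $\ell$ is maximal, the vectors $v_{k_j}(x)$ form a basis of $E(x)$ for $x$ near $o$, and $\Pi(x)$ is a smooth function of these vectors. In the setting (S) the functions $v_k$ are $C^r$, and we are done.

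In the setting (H) we use that the sequence $v_k(o)$ is periodic in $k$. Choosing all $k_j\ge0$, we get $\|\Pi(y)-\Pi(z)\|\le Kd^s(y,z)^r$ near $o$. Choosing all $k_j\le0$, we get $\|\Pi(x)-\Pi(y)\|\le Kd^u(x,y)^r$ near $o$. It remains to take $y=[x,z]$.
\end{proof}

We choose an isomorphism $\Phi(q):\R^\ell\to E(q)$ and define $\xi\in\R^\ell$ by $\Phi(q)\xi=v(q)$. We set $\Phi(f^jq)=\F(q,j)\Phi(q)$, which is consistent by \eqref{trivial}, and $\Phi(x)=\Pi(x)\Phi(o)$ for $x$ near $o\in\orb$. In a neighborhood of $\orb$ the map $\Phi(x)$ is an isomorphism onto $E(x)$. Both $\Phi$ and its left inverse $\Phi^+=(\Phi^*\Phi)^{-1}\Phi^*$ are $C^r$ there. In this frame $F|_E$ is given by the matrix $T(x)=\Phi^+(fx)F(x)\Phi(x)$, so that
\begin{equation}\label{frame}
F(x)\Phi(x)=\Phi(fx)T(x),\qquad\text{and}\qquad T=\Id\ \text{ on }\orb .
\end{equation}
We fix $\e_0\in(0,1)$ so small that $T$ is defined and close to $\Id$ on the $3\e_0$-neighborhood of $\orb$, and likewise for $f^{-1}$. On this neighborhood $T$ satisfies \eqref{Fhol}. We will use the elementary inequality for ordered products
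\begin{equation}\label{prod}
\Big\|\prod M_i-\prod M_i'\Big\|\le\exp\Big(\sum\|M_i-\Id\|+\sum\|M_i'-\Id\|\Big)\sum\|M_i-M_i'\| .
\end{equation}

For $x\in W^s_{\e_0}$ we have $\|T(f^ix)^{-1}-\Id\|\le Ke^{-\alpha\la i}$. Hence the products $\T(x,n)^{-1}=T(x)^{-1}\cdots T(f^{n-1}x)^{-1}$ converge, and we define
\begin{equation}\label{ws}
w^s(x)=\Phi(x)\lim_{n\to\infty}\T(x,n)^{-1}\xi .
\end{equation}
Then $w^s(q)=v(q)$, and \eqref{prod} gives
\begin{equation}\label{local}
\|w^s(x)\|\le K,\qquad\|w^s(x)-w^s(y)\|\le Kd^s(x,y)^\alpha\qquad\text{for } x,y\in W^s_{\e_0}.
\end{equation}
By \eqref{frame} we have $w^s(fx)=F(x)w^s(x)$. By \eqref{shift}, $w^s$ extends uniquely to a function on $W^s$ satisfying this equation. The same construction for $f^{-1}$, with the same $\Phi$ and $\xi$, gives a function $w^u$ on $W^u$ with $w^u(fx)=F(x)w^u(x)$.

\begin{lemma}\label{match}
If $z\in H$, then $w^s(z)=w^u(z)$. This vector is a limit of vectors $\F(p,l)v(p)$ with $l\in\N$ and periodic points $p$ tending to $q$.
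\end{lemma}

\begin{proof}
We let $n,l\to\infty$ along sequences for which $f^nz\to q$ and $f^{-l}z\to q$. Then $\delta=\dist(f^{-l}z,f^nz)\to0$, and the closing property gives points $y=f^{l+n}y$ with
\begin{equation}\label{shadow}
\dist(f^iy,f^iz)\le c\,\delta\,e^{-\la\min\{l+i,\,n-i\}},\qquad -l\le i\le n .
\end{equation}
In particular, $y\to z$ and $p=f^{-l}y=f^ny\to q$. Let $u=\F(p,l)v(p)$. By \eqref{fix},
$$u=\F(y,-l)^{-1}v(p)=\F(y,n)^{-1}v(p).$$
Fix $k\ge0$ with $f^kz\in W^s_{\e_0}$. For small $\delta$ the points $f^iy$, $k\le i\le n$, are within $2\e_0$ of $\orb$. Since $v(p)\in E(p)$, we obtain from \eqref{frame}
$$u=\F(y,k)^{-1}\,\Phi(f^ky)\,\T(f^ky,n-k)^{-1}\,\Phi^+(p)v(p).$$
Here $\Phi^+(p)v(p)\to\xi$. By \eqref{shadow} we have $\sum_{i=k}^{n-1}\|T(f^iy)^{-1}-T(f^iz)^{-1}\|\le K\delta^\alpha$, so \eqref{prod} yields
$$\|\T(f^ky,n-k)^{-1}-\T(f^kz,n-k)^{-1}\|\le K\delta^\alpha\to0 .$$
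Therefore $u\to\F(z,k)^{-1}w^s(f^kz)=w^s(z)$. The same argument applied to $u=\F(y,-l)^{-1}v(p)$ shows that $u\to w^u(z)$.
\end{proof}

We have no control of the bundle $E$ away from $\orb$, and we do not yet know that $w^s$ and $w^u$ are bounded. So we estimate their regularity relative to
$$S(R)=1+\max\Big\{\sup_{W^s_R}\|w^s\|,\ \sup_{W^u_R}\|w^u\|\Big\},\qquad R\ge1 .$$
By \eqref{shift}, \eqref{local} and invariance of $w^s$ and $w^u$, this nondecreasing function is finite and satisfies
\begin{equation}\label{double}
S(2R)\le KS(R).
\end{equation}
In the setting (S) we choose the discs in Section \ref{leaves} so that $d^s(x,\cdot)\le\e_0/2$ on $\varphi^s_x(\D)$, and similarly for the unstable discs. Below, the constants $K$ do not depend on $R$.

\begin{lemma}\label{mainest}
If $R\ge1$, $x\in W^s_R$ and $d^s(x,y)\le\delta_1$, then
\begin{equation}\label{est}
\|w^s(x)-w^s(y)\|\le KR^{\,b}S(R)\,d^s(x,y)^\alpha .
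\end{equation}
In the setting {\rm(S)} we also have
\begin{equation}\label{estr}
\|w^s\circ\varphi^s_x\|_r\le KR^{\,a}S(R).
\end{equation}
The corresponding estimates hold for $w^u$.
\end{lemma}

\begin{proof}
{\em Setting} (H). Here $\alpha=r$ and $b=a$. Let $n$ be the least integer with $2Re^{-\la n}\le\e_0$. Then $f^nx,f^ny\in W^s_{\e_0}$ and $e^{\la n}\le KR$. Iterating the equation $w^s(x)=F(x)^{-1}w^s(fx)$, we obtain
\begin{align*}
w^s(x)-w^s(y)={}&\sum_{i=0}^{n-1}\F(y,i)^{-1}\big(F(f^ix)^{-1}-F(f^iy)^{-1}\big)\,w^s(f^{i+1}x)\\
&+\F(y,n)^{-1}\big(w^s(f^nx)-w^s(f^ny)\big).
\end{align*}
By \eqref{growth}, \eqref{Fhol} and \eqref{local}, the norm of the right side is at most
$$KS(R)\,d^s(x,y)^r\sum_{i=0}^ne^{(\kappa'-r\la)i},$$
and \eqref{est} follows from \eqref{sum}.

\vskip.1cm
{\em Setting} (S). Here $\alpha=1$ and $b=a/r$. We write $\varphi_x=\varphi^s_x$ and $r=k+\tau$, and start with inequalities of Lasota--Yorke type. For large $N$ the map $h_x=\varphi_{f^Nx}^{-1}\circ f^N\circ\varphi_x$ sends $\D$ into itself. Let $\Psi_x=\F(\varphi_x(\cdot),N)^{-1}$ and $\kappa<\kappa''<\kappa'$. By \eqref{rate} and Theorem \ref{kalinin}, there is $K_0$ independent of $N$ and $x$ such that
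$$\|Dh_x\|_0\le K_0e^{-\la N}\qquad\text{and}\qquad\|\Psi_x\|_0\le K_0e^{\kappa''N}.$$
Let $g$ be a $C^r$ function on $\D$. The $k$-th derivative of $\Psi_x\cdot(g\circ h_x)$ is the sum of $\Psi_x\cdot(D^kg\circ h_x)(Dh_x,\dots,Dh_x)$ and of terms which involve only derivatives of $g$ of order less than $k$. Hence
$$\|\Psi_x\cdot(g\circ h_x)\|_r\le\|\Psi_x\|_0\,\|Dh_x\|_0^{\,r}\,[g]_r+K_N\max_{i\le k}\|D^ig\|_0,$$
where $K_N$ does not depend on $x$ and $g$. The same is true with $\Id$ in place of $\Psi_x$. We fix a sufficiently large $N$, and then apply \eqref{interp} with a sufficiently small $\eta$. This gives
\begin{align}
\|\Psi_x\cdot(g\circ h_x)\|_r&\le e^{(\kappa'-r\la)N}\|g\|_r+K\|g\|_0,\label{LY}\\
\|g\circ h_x\|_r&\le\tfrac12\|g\|_r+K\|g\|_0 .\label{LY0}
\end{align}

Let $t_i$ be the supremum of $\|(T^{-1}-\Id)\circ f^i\circ\varphi_x\|_r$ over $x\in W^s_{\e_0/2}$. Each $t_i$ is finite, and \eqref{LY0} gives $t_{i+N}\le\frac12t_i+Ke^{-\la i}$. Hence $\sum t_i<\infty$. So the product in \eqref{ws} converges in $C^r$ on each of these discs, and
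\begin{equation}\label{base}
\|w^s\circ\varphi_x\|_r\le K\qquad\text{for } x\in W^s_{\e_0/2}.
\end{equation}

Now let $x\in W^s_R$, and let $J$ be the least integer with $Re^{-\la JN}\le\e_0/2$. We put $x_j=f^{jN}x$ and $g_j=w^s\circ\varphi_{x_j}$. Then $g_j=\Psi_{x_j}\cdot(g_{j+1}\circ h_{x_j})$. Also $\|g_j\|_0\le S(2R)\le KS(R)$, and $\|g_J\|_r\le K$ by \eqref{base}. Applying \eqref{LY} $J$ times and using \eqref{sum}, we get
$$\|g_0\|_r\le KS(R)\sum_{j=0}^Je^{(\kappa'-r\la)jN}\le KR^{\,a}S(R),$$
which is \eqref{estr}. By \eqref{interp} it follows that $\|Dg_0\|_0\le KR^{\,a/r}S(R)$. Together with \eqref{indisc} this gives \eqref{est}.
\end{proof}

The next proposition compares the growth in \eqref{est} with the density in Lemma \ref{dense}. This is where we need $b<\alpha$, that is, $\kappa'<2r\la$.

\begin{proposition}\label{extend}
The function $S(R)$ is bounded. There is an $(\alpha-b)$-H\"older function $w:X\to\R^d$ which equals $w^s$ on $W^s$ and $w^u$ on $W^u$.
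\end{proposition}

\begin{proof}
Let $R$ be large and $x\in W^s_R$. By Lemma \ref{dense} there is $z\in H_{R/4}$ with $\dist(x,z)\le4c_1/R$. For $y=[z,x]$ both $d^u(z,y)$ and $d^s(y,x)$ are at most $4cc_1/R\le\delta_1$. Hence $y\in W^u_{R/2}\cap W^s$, and $w^s(y)=w^u(y)$ by Lemma \ref{match}. Now \eqref{est} gives
$$\|w^s(x)\|\le\|w^u(y)\|+KR^{\,b-\alpha}S(R).$$
Combining this with the symmetric estimate for $w^u$ and with \eqref{double}, we obtain
$$S(R)\le S(R/2)+KR^{\,b-\alpha}S(R)\le\big(1+KR^{\,b-\alpha}\big)\,S(R/2).$$
Since $\prod_j(1+K2^{j(b-\alpha)})$ converges, $S$ is bounded.

It follows that for all $R\ge1$
\begin{equation}\label{cross}
\|w^u(x)-w^s(z)\|\le KR^{\,b}\dist(x,z)^\alpha\qquad\text{for } x\in W^u_R,\ z\in W^s_R .
\end{equation}
Indeed, if $\dist(x,z)<\min\{\delta_0,\delta_1/c\}$, then $y=[x,z]\in H$, and we use Lemma \ref{mainest} to compare both vectors with $w^u(y)=w^s(y)$. Otherwise \eqref{cross} holds because $S$ is bounded.

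For each $x\in X$ and $j\ge0$ we choose $x_j\in H_{2^j}$ with $\dist(x,x_j)\le c_12^{-j}$. By \eqref{cross} and Lemma \ref{match}, $\|w^s(x_j)-w^s(x_{j+1})\|\le K2^{-j(\alpha-b)}$. So the limit $w(x)=\lim_jw^s(x_j)$ exists, and
$$\|w(x)-w^s(x_j)\|\le K2^{-j(\alpha-b)}.$$
If $2^{-j-1}<\dist(x,z)\le2^{-j}$, then this inequality and \eqref{cross} for the pair $x_j,z_j$ give $\|w(x)-w(z)\|\le K2^{-j(\alpha-b)}$. Thus $w$ is $(\alpha-b)$-H\"older.

Finally, if $x\in W^s$, then \eqref{cross} applies to the pair $x_j,x$ with $R=2^j$ for all large $j$, and shows that $w(x)=w^s(x)$. Similarly, $w=w^u$ on $W^u$.
\end{proof}

Since $H$ is dense and $w$ is continuous, statements (a) and (c) of Theorem \ref{section} follow from the invariance of $w^s$ and from Lemma \ref{match}. In the setting (H) we have $\alpha-b=r-a$, so (b) follows from \eqref{sum} and the choice of $\kappa'$.

In the setting (S) we need one more step. For $a=0$ the next proposition is a form of Journ\'e's lemma \cite{J}. We prove it by rescaling and compactness, in the spirit of Simon's proof of the Schauder estimates \cite{Si}.

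\begin{proposition}\label{journe}
In the setting {\rm(S)}, let $0\le a<r<\infty$ and let $u:X\to\R$ be H\"older continuous. Suppose that for every $x\in X$ and $\delta\in(0,1)$ there is a point $z$ with
$$\dist(x,z)\le\delta\qquad\text{and}\qquad\|u\circ\varphi^s_z\|_r+\|u\circ\varphi^u_z\|_r\le K\delta^{-a}.$$
Then $u$ is $C^\beta$ for every $\beta<r-a$.
\end{proposition}

\begin{proof}
The assumption is preserved when $u$ is multiplied by a smooth function. So we may suppose that $u$ is supported in a coordinate chart, and view it as a compactly supported function on a Euclidean space. We may also suppose that $\beta>0$ is not an integer. Let $\gamma<\min\{1,\beta\}$ be a positive H\"older exponent of $u$. We denote by $\mathcal P$ the space of polynomials of degree at most $\lfloor\beta\rfloor$, and set
$$\omega(x,t)=\min_{P\in\mathcal P}\ \sup_{B(x,t)}|u-P|,$$
where $B(x,t)$ is the Euclidean ball. By Campanato's characterization of H\"older spaces \cite{Ca}, $u$ is $C^\beta$ provided that $t^{-\beta}\omega(x,t)$ is bounded over all $x$ and $t>0$. Suppose that it is not bounded.

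\vskip.1cm
{\em Choice of scales.} Since $\omega(x,t)\le Kt^\gamma$, the supremum of $\omega(x,t)/(t^\beta+j^{-1}t^\gamma)$ is finite for each $j\in\N$. It tends to infinity with $j$. We choose $x_j,t_j$ at which the ratio is at least half of this supremum, and put $e_j=\omega(x_j,t_j)$. Then $e_jt_j^{-\beta}\to\infty$, and hence $t_j\to0$. Also
\begin{equation}\label{peak}
\omega(x,st_j)\le2e_j\max\{s^\beta,s^\gamma\}\qquad\text{for all } x\text{ and all } s>0 .
\end{equation}
Since $e_j>0$, the point $x_j$ is within $t_j$ of the support of $u$. Passing to a subsequence, we assume that $x_j$ converges to a point $x_\infty$ of the support. Let $P_j\in\mathcal P$ realize $\omega(x_j,t_j)$, and let
$$u_j(y)=e_j^{-1}\,(u-P_j)(x_j+t_jy).$$
On $B(0,1)$ we have $|u_j|\le1$, and the uniform distance from $u_j$ to $\mathcal P$ equals $1$. By \eqref{peak}, on any ball of radius $s$ the function $u_j$ is within $2\max\{s^\beta,s^\gamma\}$ of an element of $\mathcal P$.

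\vskip.1cm
{\em Compactness.} Let $Q_i$ be such approximating polynomials on the balls $B(0,2^i)$, $i\ge0$, with $Q_0=0$. Then $|Q_{i+1}-Q_i|\le K2^{i\beta}$ on $B(0,2^i)$. Hence $|Q_{i+1}-Q_i|\le K2^{i\beta}(s2^{-i})^{\lfloor\beta\rfloor}$ on $B(0,s)$ for $s\ge2^i$. Summing over such $i$ and using $\beta>\lfloor\beta\rfloor$, we get
\begin{equation}\label{poly}
|u_j|\le Ks^\beta\quad\text{on } B(0,s),\qquad s\ge1 .
\end{equation}
Taking $s=1/t_j$, we see that $|P_j|\le Ke_jt_j^{-\beta}$ on $B(x_j,1)$ for large $j$. Since $\mathcal P$ is finite dimensional, the same bound holds there for all derivatives of $P_j$.

Next let $y$ range over a bounded set, and let $Q_i$ now denote approximating polynomials for $u_j$ on $B(y,2^{-i})$, $i\ge0$. The coefficients of $Q_0$ are bounded by \eqref{poly}, and $|Q_{i+1}-Q_i|\le K2^{-i\gamma}$ on $B(y,2^{-i-1})$. Summing the resulting bounds for the gradients, we get $|\nabla Q_i|\le K2^{i(1-\gamma)}$ on $B(y,2^{-i})$. So the oscillation of $u_j$ on this ball is at most $K2^{-i\gamma}$.

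Thus the functions $u_j$ are equicontinuous on bounded sets, and a subsequence converges locally uniformly to a function $u_\infty$. It satisfies \eqref{poly}, and its distance to $\mathcal P$ on $B(0,1)$ equals $1$.

\vskip.1cm
{\em The limit is a polynomial.} Fix $\e>0$ with $\beta+(1+\e)a<r$, and fix a point $y$. We apply the assumption at $x_j+t_jy$ with $\delta=t_j^{1+\e}$ and obtain points $z_j$. Let $\varphi_j$ be the map $\varphi^s_{z_j}$ restricted to a small ball of fixed radius and written in the chart. Along a subsequence, $D\varphi_j(0)$ converges to a linear isomorphism $L$ onto $E^s(x_\infty)$. Then
$$\psi_j(\zeta)=t_j^{-1}\big(\varphi_j(t_j\zeta)-x_j\big)\ \to\ y+L\zeta$$
locally uniformly. Using the bound on the derivatives of $P_j$ and the inequality $e_j\ge t_j^\beta$, we obtain for large $j$
$$[u_j\circ\psi_j]_r=\frac{t_j^r}{e_j}\,[(u-P_j)\circ\varphi_j]_r\le K\frac{t_j^r}{e_j}\Big(t_j^{-(1+\e)a}+e_jt_j^{-\beta}\Big)\le Kt_j^{\,r-\beta-(1+\e)a}.$$
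The right side tends to zero. Hence the difference between $u_j\circ\psi_j$ and its Taylor polynomial at $0$ of degree $\lceil r\rceil-1$ tends to zero locally uniformly. So $u_\infty(y+L\zeta)$ is a polynomial in $\zeta$ of degree less than $r$.

We have shown that $u_\infty$ is a polynomial of degree less than $r$ on every translate of $E^s(x_\infty)$. The same holds for $E^u(x_\infty)$. These subspaces are complementary, so Lagrange interpolation along one of them shows that $u_\infty$ is a polynomial. By \eqref{poly} it belongs to $\mathcal P$, which is a contradiction.
\end{proof}

Since $S$ is bounded, Lemma \ref{dense} and estimate \eqref{estr} with $R=c_1/\delta$ show that each coordinate of $w$ satisfies the assumption of Proposition \ref{journe}. Hence $w$ is $C^\beta$ for all $\beta<r-a$. Letting $\kappa'$ tend to $\kappa$ in \eqref{sum}, we obtain (b) in the setting (S). Theorem \ref{section} is proved. \qed

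%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{example}}\label{proof-example}

Like the examples in \cite{PW,S13}, our cocycles are triangular. They are built from a function $w$ which is very small at both ends of certain long orbit segments and much larger in the middle. The cocycles involve only the values at the ends, while any conjugacy involves the values in the middle. We denote $\sigma=2r-\kappa/\la$.

The map $f$ has five fixed points, since $|\det(f-\Id)|=5$. We label them $p_0,p_1^\pm,p_2^\pm$. For $j=1,2$ we take a point $z_j$ in the intersection of the unstable line of $p_j^+$ and the stable line of $p_j^-$, and set
$$\Lambda_j^+=\{p_j^+\}\cup\{f^iz_j:\ i<0\},\qquad\Lambda_j^-=\{p_j^-\}\cup\{f^iz_j:\ i\ge0\}.$$
These four compact sets and $\{p_0\}$ are pairwise disjoint. We choose $C^\infty$ functions $\mu:\mathbb T^2\to[e^{-\kappa},e^\kappa]$ and $h:\mathbb T^2\to[1,2]$ such that
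$$\mu(p_0)=e^\kappa,\qquad\text{and}\qquad\mu=e^{\pm\kappa},\quad h=j\quad\text{in a neighborhood of }\Lambda_j^\pm .$$
Let $e_s,e_u$ be unit eigenvectors of $f$ for $e^{-\la}$ and $e^\la$. For a small $\e>0$ and $N\in\N$ we consider the squares
$$Q_{j,N}=\{z_j+e^{-\la N}(se_s+te_u):\ s,t\in[\e,2\e]\}.$$
For $-N\le i\le N+1$ the rectangle $f^iQ_{j,N}$ lies within $K\e$ of $f^iz_j$. So for small $\e$ these rectangles stay away from $p_0$ and lie in pairwise disjoint neighborhoods of the sets $\Lambda_j^\pm$ on which $\mu$ and $h$ are constant.

We claim that for small $\e$ all these rectangles are pairwise disjoint. Suppose that $f^iQ_{j,N}$ meets $f^{i'}Q_{j',N'}$, where $|i|\ge|i'|$. Then $j=j'$, and $i,i'$ are both negative or both nonnegative. Hence $-N\le i-i'\le N+1$. Since $f^{i-i'}Q_{j,N}$ meets $Q_{j,N'}$, the point $f^{i-i'}z_j$ is within $2K\e$ of $z_j$. As $z_j$ is not periodic and is isolated in its orbit closure, this forces $i=i'$. Then $N=N'$ because $e^\la>2$.

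We fix a nonzero $C^\infty$ function $\theta$ with support in $(\e,2\e)^2$. For $-N\le i\le N+1$ we define a smooth function $\theta_{j,N,i}$, vanishing outside $f^iQ_{j,N}$, by
$$\theta_{j,N,i}\big(f^i(z_j+e^{-\la N}(se_s+te_u))\big)=e^{-\sigma\la N-\kappa|i|}\,\theta(s,t).$$
By the choice of $\mu$ we have $\theta_{j,N,i+1}\circ f=\mu\,\theta_{j,N,i}$ for $|i|\le N$. We set
$$w=\sum_{j,N}\ \sum_{|i|\le N}\theta_{j,N,i},\qquad g=w\circ f-\mu w=\sum_{j,N}\big(\theta_{j,N,-N}-\theta_{j,N,N+1}\big)\circ f .$$
At each point at most one term of each sum is nonzero.

The function $g$ is $C^r$. Indeed, for $i=-N$ and $i=N+1$ the function $\theta_{j,N,i}$ is obtained from $\theta$ by an affine change of variables with derivative of norm at most $Ke^{2\la N}$, and by multiplication by a number at most $e^{-\sigma\la N-\kappa N}=e^{-2r\la N}$. So these functions are bounded in $C^r$. Their supports are disjoint, so the difference of the values of a derivative of a partial sum at two points involves at most two terms. Hence the partial sums are also bounded in $C^r$, and their pointwise limit is $C^r$ by the Arzel\`a--Ascoli theorem.

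Let $\tilde\mu=\mu\cdot(h\circ f)/h$. We define the $C^r$ functions
$$A=\begin{pmatrix}\tilde\mu&g\\0&1\end{pmatrix}\qquad\text{and}\qquad B=\begin{pmatrix}\mu&g\\0&1\end{pmatrix}.$$
Clearly $\kappa(\B)=\kappa$. At the points where $w\ne0$ we have $h\circ f=h$, so $\tilde\mu w=\mu w$. Therefore, with $M=\left(\begin{smallmatrix}1&w\\0&1\end{smallmatrix}\right)$,
$$A=(M\circ f)\begin{pmatrix}\tilde\mu&0\\0&1\end{pmatrix}M^{-1}\qquad\text{and}\qquad B=(M\circ f)\begin{pmatrix}\mu&0\\0&1\end{pmatrix}M^{-1}$$
at every point. The products of $\mu$ and $\tilde\mu$ over any periodic orbit coincide. Hence $A$ and $B$ have equal periodic data.

Now let $C=(c_{kl})$ be a continuous solution of \eqref{C}. We compare the entries in $AC=(C\circ f)B$. The lower left entry gives $c_{21}=\mu\cdot(c_{21}\circ f)$. Since $\mu(p_1^-)<1$, the function $c_{21}$ vanishes on the stable line of $p_1^-$, and by density it vanishes everywhere. The diagonal entries then show that $c_{11}/h$ and $c_{22}$ are $f$-invariant. So $c_{11}=\eta_1h$ and $c_{22}=\eta_2$ with nonzero constants $\eta_1,\eta_2$. The upper right entry gives
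$$c_{12}\circ f-\tilde\mu\,c_{12}=(\eta_2-\eta_1\,h\circ f)\,g .$$
The function $(\eta_2-\eta_1h)w$ satisfies the same equation, again because $h\circ f=h$ where $w\ne0$. Thus the difference $\Delta=c_{12}-(\eta_2-\eta_1h)w$ satisfies $\Delta\circ f=\tilde\mu\Delta$. It is bounded near $p_0$, and $\tilde\mu(p_0)>1$, so it vanishes on the stable line of $p_0$. This line is dense, and the restriction of $w$ to $Q_{j,N}$ is continuous. Hence
\begin{equation}\label{c12}
c_{12}\big(z_j+e^{-\la N}(se_s+te_u)\big)=(\eta_2-j\eta_1)\,e^{-\sigma\la N}\,\theta(s,t)
\end{equation}
for all $s,t\in[\e,2\e]$ and $N\in\N$. We choose $j\in\{1,2\}$ with $\eta_2-j\eta_1\ne0$.

If $\sigma\le0$, then the oscillation of $c_{12}$ on $Q_{j,N}$ does not tend to zero as $N\to\infty$. This contradicts continuity at $z_j$ and proves (i).

Let $\sigma>0$, and suppose that $c_{12}$ is $C^\beta$ with $\beta>\sigma$. Then on $Q_{j,N}$ it is within $Ke^{-\beta\la N}$ of a polynomial of degree less than $\beta$. By \eqref{c12}, $\theta$ is a uniform limit of such polynomials on $[\e,2\e]^2$, and so is itself a polynomial there. This is impossible, since $\theta$ is nonzero and vanishes near the boundary. This proves (ii). \qed

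%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{holder} and Theorem \ref{smooth}}

We prove the theorems in the form given in the first remark after Theorem \ref{smooth}, writing $r=\alpha$ in the case of Theorem \ref{holder}. Thus $A,B:X\to G$ and $C_0:V\to G$ are $C^r$ functions with values in a closed subgroup $G$ of $GL(m,\R)$. The matrices $\A(p,n)$ and $\B(p,n)$ are conjugate whenever $f^np=p$, and
\begin{equation}\label{C0}
\A(p,n)=C_0(p)\,\B(p,n)\,C_0(p)^{-1}\qquad\text{if } f^np=p\in V .
\end{equation}
Equality of the periodic data is the case $V=X$, $C_0=\Id$.

We identify the space of pairs of $m\times m$ matrices with $\R^d$, $d=2m^2$, and define a $C^r$ function $F:X\to GL(d,\R)$ by
$$F(x)(Y,Z)=\big(A(x)\,Y\,B(x)^{-1},\ B(x)\,Z\,A(x)^{-1}\big).$$
The set $\Gamma=\{(Y,Y^{-1}):Y\in G\}$ is closed in $\R^d$ and is preserved by every $F(x)$. If $f^np=p$, the eigenvalues of $\F(p,n)$ have the form $(\rho/\rho')^{\pm1}$, where $\rho$ is an eigenvalue of $\A(p,n)$ and $\rho'$ is an eigenvalue of $\B(p,n)$. These two matrices have the same spectrum. So the eigenvalue assumption of Theorem \ref{section} holds with $\kappa=\kappa(\B)$. For $r=\infty$ the inequality $\kappa<2r\la$ is automatic.

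Let $\chi$ be a $C^r$ function with compact support in $V$ which equals $1$ on a nonempty open set $V'$. We define $v=\chi\cdot(C_0,C_0^{-1})$ on $V$ and $v=0$ elsewhere. Then $v$ is $C^r$, and \eqref{C0} implies \eqref{fix} at all periodic points.

We apply Theorem \ref{section}. Since $U$ is open and dense and periodic points are dense, we can choose a periodic point $q\in U\cap V'$. Let $w$ be the corresponding function. For $p\in V'$ all vectors $\F(p,l)v(p)$ belong to $\Gamma$, so by (c) all values of $w$ belong to $\Gamma$. Thus $w=(C,C^{-1})$ for a function $C:X\to G$. By (a) we have $C(fx)=A(x)C(x)B(x)^{-1}$, which is \eqref{C}. By (b), $C$ has the regularity stated in Theorems \ref{holder} and \ref{smooth}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
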